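\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Determination of a Generic Potential of the Periodic Multidimensional Schr\"{o}dinger Operator from One Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every flat torus of dimension $d\geq2$ a generic smooth potential is determined, up to the isometries of the torus, by the eigenvalues of the Schr\"{o}dinger operator. It is also determined, up to translation and inversion, by the first band function near the origin. For every bounded potential in $W_2^1$ the latter data give Veliev's spectral invariants by explicit limits.
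\end{abstract}

\section{Introduction}

This paper concerns the inverse problem for the operator
\[
L(q)=-\Delta+q(x),\qquad x\in\R^d,\quad d\geq2 .
\]
All potentials are real, bounded and periodic with respect to a fixed, arbitrary lattice $\Omega$. After a dilation the torus $F=\R^d/\Omega$ has measure $1$. We write $q=\sum_{\gamma\in\Gamma}q_\gamma e^{i(\gamma,x)}$, where $\Gamma$ is the dual lattice, and $\|\cdot\|$ for the norm of $L_2(F)$. Let $L_t(q)$ be $L(q)$ with the conditions $u(x+\omega)=e^{i(t,\omega)}u(x)$, $\omega\in\Omega$. Its eigenvalues $\Lambda_1(t)\leq\Lambda_2(t)\leq\dots$ are the band functions, and the single sequence $\Lambda_n(0)$ is the \emph{periodic spectrum}. Let $G$ be the finite group of orthogonal maps preserving $\Omega$. The potentials $q(\pm x+a)$ have the same band functions as $q$, and the potentials $q(gx+a)$, $g\in G$, have the same periodic spectrum. The problem is whether there are any others.

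For a subspace $P$ spanned by elements of $\Gamma$ put $q^P=\sum_{\gamma\in\Gamma\cap P}q_\gamma e^{i(\gamma,x)}$. This is an average of translates of $q$. An element $\delta\in\Gamma$ is called maximal if it generates $\Gamma\cap\delta\R\neq\{0\}$. For such $\delta$ write $q^\delta=q^{\delta\R}=Q(\zeta)$, $\zeta=(\delta,x)$, and let $\mu_n(v)$, $\varphi_{n,v}$ be the eigenvalues and the eigenfunctions, normalized in $L_2(F)$, of
\begin{equation}\label{hill}
-|\delta|^2y''+Q(\zeta)y=\mu y,\qquad y(\zeta+2\pi)=e^{2\pi iv}y(\zeta).
\end{equation}
If $P$ is a plane spanned by $\delta$ and another element of $\Gamma$, and $b\in P$ is a unit vector orthogonal to $\delta$, put
\[
q_{\delta,b}(x)=\sum_{\gamma\in(\Gamma\cap P)\setminus\delta\R}\frac{\gamma}{(b,\gamma)}\,q_\gamma e^{i(\gamma,x)},
\]
\begin{equation}\label{JI}
J(\delta,b,n,v)=\int_F|q_{\delta,b}|^2|\varphi_{n,v}|^2dx,\qquad
I(\delta,b)=\int_F|q_{\delta,b}|^2q^\delta\,dx .
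\end{equation}
Veliev \cite[Theorem 5]{V1} obtained $\mu_n(v)$ and (\ref{JI}) constructively from the set of all band functions, provided $q\in W_2^s(F)$ with $s\geq6\cdot3^d(d+1)^2+d$. (His $b$ has a different length, and his remaining invariants are computed from $\mu_n(v)$ and $J$.) The invariance of $\mu_n(v)$, and of the analogues of $J$ at the band edges, goes back to Eskin, Ralston and Trubowitz \cite{E1,E2}; see also \cite{FKT}.

The following was known about the potential itself. Suppose that $|\omega|=|\omega'|$ implies $\omega=\pm\omega'$ in $\Omega$. Then two analytic potentials with the same periodic spectrum have the same band functions \cite{E1}. For such lattices and $d=2$, the paper \cite{E2} gives a $C^\infty$-dense set of analytic potentials whose isospectral sets are finite modulo translations, and a smaller dense set on which uniqueness holds. Waters \cite{Wa} enlarged the first of these sets. For $d=3$, Veliev \cite{V2,V3} reconstructed special trigonometric polynomials, which form a dense set, from all the band functions. These sets consist of analytic functions and so are meagre in $C^\infty(F)$. We know of no earlier uniqueness theorem on a residual set, even with all the band functions given.

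We prove three results, for every $d\geq2$ and every lattice.

\emph{Theorem 1.} The function $\Lambda_1$ near $t=0$ gives $\mu_n(v)$ for every bounded $q$. It gives the invariants (\ref{JI}) if also $q\in W_2^1(F)$.

\emph{Theorem 2.} If $q$ is analytic and its effective mass satisfies an explicit generic condition, then the periodic spectrum determines $\Lambda_1$ near $t=0$ up to the action of $G$.

\emph{Theorem 3} (the main result). For $q$ in a residual subset of $C^\infty(F)$, the only bounded potentials with the same periodic spectrum as $q$ are $q(gx+a)$, $g\in G$. The only ones with the same $\Lambda_1$ near $t=0$ are $q(\pm x+a)$. The same holds in $C^k(F)$, in $W_2^s(F)$ for $s>d/2$, and, if $d\geq3$, in spaces of analytic functions.

Some exceptional set is unavoidable. Indeed, if $q=Q((\delta,x))$, then every isospectral deformation of the Hill potential $Q$ preserves all the band functions.

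The scheme of the proof is as follows. We continue $\Lambda_1$ to imaginary quasimomenta, where there are no resonances, and read the invariants off at infinity. The periodic spectrum of an analytic potential determines the averages of the heat traces over spheres in the $t$-space, and Laplace's method extracts the Taylor series of $\Lambda_1$ from them. Finally we add to a trigonometric polynomial several small groups of high harmonics. Their invariants $I$ are values of Hermitian forms in the low Fourier coefficients. An extremal choice of the amplitudes forces every isospectral potential to have almost the same moduli and triple products of these coefficients. Baire's theorem then gives exact uniqueness.

Several ingredients are borrowed. The splitting of the heat trace according to $\omega\in\Omega$ and the passage to $q^P$ come from \cite{E1}. Additional small or high harmonics are used, in other ways, in \cite{E2,V2}. Lemma 1(a) is an instance of the large drift limit of \cite{BHN}. Lemma 2 has a one-dimensional predecessor in \cite{Tr}, Lemma 4(b) is in the spirit of \cite{Wo}, and the recovery of phases from triple products is familiar from crystallography.

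Section 2 derives the theorems from six lemmas, which are proved in Section 3. Two calculations are placed in the appendices.

\section{The Proofs of the Main Results}

The letters $C,c$ denote positive constants, which may change from line to line. For $\xi\in\R^d$ consider on $F$ the operator
\[
A_\xi(q)=-\Delta+2(\xi,\nabla)+q .
\]
By the Krein--Rutman theorem exactly one of its eigenvalues, $E(\xi;q)$, has a nonnegative eigenfunction. This eigenvalue is real and algebraically simple, and the eigenfunction is positive. Hence $E$ is real analytic on $\R^d$. The function $\Lambda_1$ is analytic near $0$, and conjugation by $e^{(\xi,x)}$ shows that
\begin{equation}\label{EL}
E(\xi;q)=\Lambda_1(i\xi)+|\xi|^2\quad\text{for small }\xi .
\end{equation}
So it is the same thing to know $\Lambda_1$ near $0$ and to know $E$ on $\R^d$.

Let $u$ be the positive eigenfunction with $\|u\|=1$. Integrating $A_\xi u=Eu$ gives $|E|\leq\|q\|_\infty$. Moreover
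\begin{equation}\label{Four}
\bigl(|\gamma|^2+2i(\xi,\gamma)\bigr)u_\gamma=\bigl((E-q)u\bigr)_\gamma ,
\end{equation}
and therefore, for all $\xi$,
\begin{equation}\label{apr}
\|\Delta u\|\leq2\|q\|_\infty,\qquad\|(\xi,\nabla)u\|\leq\|q\|_\infty .
\end{equation}
Let $\psi_\kappa(\zeta)$ be the positive eigenfunction of $A_{\kappa\delta}(q^\delta)$, and put $w_\kappa=\psi_\kappa\psi_{-\kappa}/\int_F\psi_\kappa\psi_{-\kappa}$.

\begin{lemma}
(a) Let $P\neq\R^d$ be a subspace spanned by elements of $\Gamma$, possibly $P=\{0\}$. Let $e\perp P$ satisfy $(e,\gamma)\neq0$ for all $\gamma\in\Gamma\setminus P$. Then
\begin{equation}\label{lim1}
E(\xi;q^P)=\lim_{\rho\to\infty}E(\xi+\rho e;q),\qquad\xi\in P .
\end{equation}
(b) If $q\in W_2^1(F)\cap L_\infty(F)$ and $\delta,P,b$ are as in (\ref{JI}), then for $\kappa\in\R$
\begin{equation}\label{lim2}
\int_F|q_{\delta,b}|^2w_\kappa\,dx=\lim_{\rho\to\infty}4\rho^2\bigl(E(\kappa\delta;q^\delta)-E(\kappa\delta+\rho b;q^P)\bigr).
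\end{equation}
\end{lemma}

\begin{theorem}
Let $q\in L_\infty(F)$ and let $\Lambda_1$ be given in a neighbourhood of $0$. Then $q_0$ and all $\mu_n(v)$ are obtained by analytic continuation and explicit limits. If also $q\in W_2^1(F)$, the same is true of $I(\delta,b)$ and of $J(\delta,b,n,v)$ for $2v\notin\Z$.
\end{theorem}

\begin{proof}
By (\ref{EL}) and (\ref{lim1}) we know $q_0$, $E(\kappa\delta;q^\delta)$, and $E(\xi;q^P)$ for $\xi\in P$. Subtracting a constant, assume $q_0=0$. Put $\mu(\kappa)=E(\kappa\delta;q^\delta)-\kappa^2|\delta|^2$. The function $e^{-\kappa\zeta}\psi_\kappa$ solves the equation in (\ref{hill}) with $\mu=\mu(\kappa)$. So the discriminant $D(\mu)$ of this equation satisfies
\[
D(\mu(\kappa))=2\cosh2\pi\kappa .
\]
The values $\mu(\kappa)$ fill a half-line, so the entire function $D$ is known. The numbers $\mu_n(v)$ are the roots of $D(\mu)=2\cos2\pi v$.

If $q\in W_2^1$, we also know the left side of (\ref{lim2}), which we call $\mathcal J(\kappa)$. In Appendix B we show that there is an entire function $D_1$ such that
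\begin{equation}\label{D1}
\mathcal J(\kappa)=-\frac{D_1}{D'}(\mu(\kappa))\quad(\kappa>0),\qquad
J(\delta,b,n,v)=-\frac{D_1}{D'}(\mu_n(v)),
\end{equation}
and that
\begin{equation}\label{Ilim}
I(\delta,b)=\lim_{\kappa\to\infty}2\mu(\kappa)\bigl(\mathcal J(\kappa)-\mathcal J(\infty)\bigr).
\end{equation}
The first formula in (\ref{D1}) determines $D_1$, and the theorem follows.
\end{proof}

We turn to the periodic spectrum. By the Feynman--Kac formula, for $\tau>0$,
\begin{equation}\label{trace}
\sum_ne^{-\tau\Lambda_n(t)}=(4\pi\tau)^{-d/2}\sum_{\omega\in\Omega}e^{i(t,\omega)-|\omega|^2/4\tau}Z(\tau,\omega;q),
\end{equation}
\begin{equation}\label{Z}
Z(\tau,\omega;q)=\int_F\mathbb E\exp\Bigl(-\tau\int_0^1q(x+s\omega+\sqrt{2\tau}B_s)\,ds\Bigr)dx ,
\end{equation}
where $B_s$ is the standard Brownian bridge in $\R^d$. Clearly $0<Z\leq e^{\tau\|q\|_\infty}$. In particular $Z(\tau,0;q)=1-q_0\tau+O(\tau^2)$, so the periodic spectrum determines $q_0$.

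We use the following consequence of a theorem of Smith \cite[Theorem 1.1]{Sm}. On a compact manifold of dimension $k$, a real bounded potential is smooth if and only if its heat trace, multiplied by $\tau^{k/2}$, has a full asymptotic expansion in nonnegative integer powers of $\tau$. Thus a bounded potential isospectral to a smooth one is smooth.

\begin{lemma}
If $q$ is real analytic and $\tilde q\in L_\infty(F)$ has the same periodic spectrum, then $\tilde q$ is real analytic.
\end{lemma}

\begin{lemma}
If $q$ and $\tilde q$ are real analytic and have the same periodic spectrum, then for all $\ell\geq0$ and $\tau>0$
\[
\sum_{|\omega|=\ell}Z(\tau,\omega;q)=\sum_{|\omega|=\ell}Z(\tau,\omega;\tilde q).
\]
\end{lemma}

The function $\Lambda_1$ is even and $\Gamma$-periodic, the eigenvalue $\Lambda_1(0)$ is simple, and by \cite{KS}
\begin{equation}\label{KS}
\Lambda_1(t)\geq\Lambda_1(0)+c\,\dist(t,\Gamma)^2 .
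\end{equation}
It follows that $\min\Lambda_2>\Lambda_1(0)$ and that the Hessian $M=M(q)$ of $\Lambda_1$ at $0$ is positive definite. The effective mass is the quadratic form $\mathcal N_q(\gamma)=(M^{-1}\gamma,\gamma)$. Fix a basis $e_1,\dots,e_d$ of $\Gamma$ and consider the condition

\medskip
\noindent\textbf{(A)} \emph{The numbers $(M^{-1}e_i,e_k)$, $i\leq k$, are linearly independent over $\mathbb Q$.}
\medskip

\noindent Under (A), the equality $\mathcal N_q(\gamma)=\mathcal N_q(\gamma')$ holds in $\Gamma$ only for $\gamma'=\pm\gamma$.

\begin{lemma}
(a) Let $S=-S$ be a finite subset of $\Gamma$ containing all $e_i$ and $e_i+e_k$, $i<k$. Then (A) holds for almost every real trigonometric polynomial with frequencies in $S$.

(b) Let $q$ satisfy (A), and let $\tilde{\mathcal N}$ be a quadratic form. Suppose that there is a bijection $\gamma\mapsto\gamma'$ of $\Gamma$ with $|\gamma'|=|\gamma|$ and $\tilde{\mathcal N}(\gamma)=\mathcal N_q(\gamma')$. Then $\tilde{\mathcal N}=\mathcal N_q\circ g$ for some $g\in G$.
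\end{lemma}

\begin{theorem}
Let $q$ be real analytic and satisfy (A). If $\tilde q\in L_\infty(F)$ has the same periodic spectrum as $q$, then for some $g\in G$ the first band functions of $\tilde q\circ g$ and $q$ coincide near $0$.
\end{theorem}

\begin{proof}
Let $\lambda$ be the common lowest eigenvalue. Let $a>0$ be a value of $|\gamma|^2$ on $\Gamma$, and choose $\eps>0$ so that $[a-\eps,a+\eps]$ contains no other value. For $z\in\R$ put
\[
\mathcal R(\tau,z;q)=\tau^{d/2}\int_{||t|^2-a|<\eps}e^{z\sqrt\tau(|t|^2-a)/2}\sum_ne^{-\tau(\Lambda_n(t)-\lambda)}\,dt .
\]
Here (\ref{trace}) is integrated against a radial function of $t$, whose Fourier transform depends only on $|\omega|$. So Lemmas 2 and 3 give
\begin{equation}\label{RR}
\mathcal R(\tau,z;q)=\mathcal R(\tau,z;\tilde q).
\end{equation}
Fix $z$ and let $\tau\to\infty$. By (\ref{KS}), the terms with $n\geq2$, and the points $t$ outside small balls of radius $r$ around the lattice points, contribute $O(e^{-c\tau})$. The substitution $t=\gamma+y/\sqrt\tau$ gives
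\begin{equation}\label{Lap}
\mathcal R=\sum_{|\gamma|^2=a}\int_{|y|<r\sqrt\tau}e^{z(\gamma,y)+z|y|^2/(2\sqrt\tau)}\,e^{-\tau(\Lambda_1(y/\sqrt\tau)-\lambda)}\,dy+O(e^{-c\tau}).
\end{equation}
By (\ref{KS}) and dominated convergence,
\[
\lim_{\tau\to\infty}\mathcal R=(2\pi)^{d/2}(\det M)^{-1/2}\sum_{|\gamma|^2=a}e^{z^2\mathcal N_q(\gamma)/2}.
\]
Distinct exponentials are linearly independent. Hence (\ref{RR}) shows that $\mathcal N_q$ and $\mathcal N_{\tilde q}$ take the same values, with multiplicities, on each sphere of $\Gamma$. The first band function of $\tilde q\circ g$ is $\tilde\Lambda_1(gt)$, where $\tilde\Lambda_1$ is that of $\tilde q$. So by Lemma 4(b) we may replace $\tilde q$ by some $\tilde q\circ g$ and assume $M(\tilde q)=M(q)$.

Suppose that $\tilde\Lambda_1(t)-\Lambda_1(t)=\Pi(t)+O(|t|^{m+1})$, where $\Pi\neq0$ is an even homogeneous polynomial of degree $m>2$. Subtract the two formulas (\ref{Lap}), multiply by $\tau^{m/2-1}$ and let $\tau\to\infty$. By (\ref{RR}) and dominated convergence,
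\[
\sum_{|\gamma|^2=a}\int_{\R^d}\Pi(y)\,e^{z(\gamma,y)-(My,y)/2}\,dy=0 .
\]
Up to a constant factor, the term with index $\gamma$ is $e^{z^2\mathcal N_q(\gamma)/2}$ times a polynomial in $z$ in which $z^m$ has the coefficient $\Pi(M^{-1}\gamma)$. By (A), only $\gamma$ and $-\gamma$ have the same exponential. Since $\Pi$ is even, $\Pi(M^{-1}\gamma)=0$. As $a$ is arbitrary, $\Pi$ vanishes on the lattice $M^{-1}\Gamma$, and so $\Pi=0$. This contradiction shows that $\tilde\Lambda_1=\Lambda_1$ near $0$.
\end{proof}

\begin{remark}
Liu \cite{Liu} has shown that the Bloch variety is irreducible modulo periodicity in every dimension. With this result, Theorem 2 implies that $\tilde q\circ g$ and $q$ have the same Bloch variety. We do not use this.
\end{remark}

Let $\mathcal X$ be a real Fr\'echet space of potentials that is continuously embedded in $L_\infty(F)$ and contains the real trigonometric polynomials as a dense subspace. If $d=2$, we assume in addition that $C^\infty(F)$ is continuously embedded in $\mathcal X$. Examples are $C^k(F)$, $0\leq k\leq\infty$, and $W_2^s(F)$, $s>d/2$. For $d\geq3$ one may also take the analytic functions with the norm $\sum|q_\gamma|e^{\sigma|\gamma|}$, $\sigma>0$.

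Put $\Gamma(m)=\{\gamma\in\Gamma:0<|\gamma|\leq m\}$. Let $\dist_m(q,\tilde q)$ be the largest of the numbers
\[
\bigl||q_\alpha|-|\tilde q_\alpha|\bigr|,\qquad
\bigl|\Rea(q_\alpha q_{\alpha'}q_{\alpha''})-\Rea(\tilde q_\alpha\tilde q_{\alpha'}\tilde q_{\alpha''})\bigr| ,
\]
or $0$ if $\Gamma(m)$ is empty. In the first, $\alpha\in\Gamma(m)$. In the second, $\alpha,\alpha',\alpha''\in\Gamma(m)$ are pairwise nonparallel and have sum $0$.

\begin{lemma}
For every $m\geq1$, every nonempty open subset of $\mathcal X$ contains a trigonometric polynomial $q$ which satisfies (A) and has the following property: $\dist_m(q,\tilde q)<1/m$ for all $\tilde q\in L_\infty(F)$ with $E(\cdot\,;\tilde q)=E(\cdot\,;q)$.
\end{lemma}

The last lemma uses the condition

\medskip
\noindent\textbf{(B)} \emph{$q_\gamma\neq0$ for all $\gamma\neq0$, and the numbers $z_\gamma=q_\gamma/|q_\gamma|$ satisfy $z_{\gamma_1}^{n_1}\cdots z_{\gamma_k}^{n_k}\neq1$ whenever $k\geq1$, the $\gamma_i\neq0$ are distinct up to sign, and the $n_i$ are nonzero integers.}

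\begin{lemma}
Let $q$ satisfy (B). If $\tilde q_0=q_0$ and $\dist_m(q,\tilde q)=0$ for all $m$, then $\tilde q(x)=q(\pm x+a)$ for some sign and some $a\in\R^d$.
\end{lemma}

\begin{theorem}
Let $d\geq2$, let $\Omega$ be any lattice, and let $\mathcal X$ be as above. There is a dense $G_\delta$ subset of $\mathcal X$ such that, for every $q$ in it and every real $\tilde q\in L_\infty(F)$, the following hold.

(a) If $\tilde q$ and $q$ have the same periodic spectrum, then $\tilde q(x)=q(gx+a)$ for some $g\in G$ and $a\in\R^d$.

(b) If the first band functions of $\tilde q$ and $q$ coincide near $0$, then $\tilde q(x)=q(\pm x+a)$ for some sign and some $a\in\R^d$.
\end{theorem}

\begin{proof}
Let $U_m$ be the set of $q\in\mathcal X$ such that every $\tilde q$ with $\|\tilde q\|_\infty\leq m$ has these two properties:

(i) if $\tilde q$ has the same periodic spectrum as $q$, then
\[
\min_{g\in G}\dist_m(q,\tilde q\circ g)<1/m;
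\]

(ii) if $E(\cdot\,;\tilde q)=E(\cdot\,;q)$, then $\dist_m(q,\tilde q)<1/m$.

\noindent By Theorem 2 and (\ref{EL}), the polynomials given by Lemma 5 lie in $U_m$. So $U_m$ is dense.

To see that $U_m$ is open, suppose that a bounded sequence $p^{(k)}$ converges weak-$*$ to $p$ in $L_\infty$. Then $\int p^{(k)}|u|^2\to\int p|u|^2$ uniformly on bounded subsets of $W_2^1(F)$, since these are precompact in $L_2$. By the minimax principle the periodic eigenvalues converge. Also $E(\xi;p^{(k)})\to E(\xi;p)$: by (\ref{apr}) the normalized positive eigenfunctions are precompact in $L_2$, and any limit is a nonnegative eigenfunction of $A_\xi(p)$. The Fourier coefficients converge too. Now let $q^{(k)}\to q$ in $\mathcal X$ with $q^{(k)}\notin U_m$, and let $\tilde q^{(k)}$ violate (i) or (ii) for $q^{(k)}$. Along a subsequence the same property is violated and $\tilde q^{(k)}$ converges weak-$*$. The limit violates that property for $q$. So the complement of $U_m$ is closed.

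Condition (B) is an intersection of countably many open dense conditions. By Baire's theorem, the $q\in\bigcap_mU_m$ that satisfy (B) form a dense $G_\delta$ set. Take such a $q$, and let $\tilde q$ be as in (a). Then (i) applies for all large $m$, and one element $g$ of the finite group $G$ serves for infinitely many $m$. Since $\dist_m$ is nondecreasing in $m$, we get $\dist_m(q,\tilde q\circ g)=0$ for all $m$. Also $\tilde q_0=q_0$. Lemma 6 now gives (a), because $G$ contains $x\mapsto-x$. In the same way (ii), Theorem 1 and Lemma 6 give (b).
\end{proof}

\begin{remark}
Theorem 3 is a uniqueness theorem and does not give an algorithm. We do not describe the exceptional set, nor do we prove that it is null for a measure on $\mathcal X$. For $d=2$, Theorems 1 and 2 apply to analytic potentials, but Theorem 3 is not proved for spaces of analytic functions.
\end{remark}

\section{The Proofs of the Lemmas}

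\subsection*{The proof of Lemma 1}

(a) Let $u_\rho$ be the normalized positive eigenfunction of $A_{\xi+\rho e}(q)$. By (\ref{apr}), every sequence $\rho\to\infty$ has a subsequence along which the eigenvalues converge to some $E$ and $u_\rho\to u$ weakly in $W_2^2$. Then $u\geq0$ and $\|u\|=1$. The second inequality in (\ref{apr}) gives $(e,\nabla)u=0$, that is, $u=u^P$. Apply the projection $f\mapsto f^P$ to the equation for $u_\rho$. It annihilates the term containing $\rho$, and $(qu)^P=q^Pu$. So in the limit $A_\xi(q^P)u=Eu$, whence $E=E(\xi;q^P)$.

(b) Write $\partial=(b,\nabla)$, $A=A_{\kappa\delta}(q^\delta)$, $E_0=E(\kappa\delta;q^\delta)$, $\psi=\psi_\kappa$ and $\psi^*=\psi_{-\kappa}$. Normalize so that $\|\psi\|=1$ and $\int\psi\psi^*=1$. The numbers $(b,\gamma)$, $\gamma\in\Gamma\cap P$, form a discrete group. So $|(b,\gamma)|\geq c$ for $\gamma\in(\Gamma\cap P)\setminus\delta\R$, and the lines in the direction $b$ are closed on the two-dimensional torus on which $q^P$ is defined. Hence there is a real $W=W^P\in W_2^1\cap L_\infty$ with
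\[
\partial W=q^P-q^\delta,\qquad W^\delta=0,\qquad\nabla W=q_{\delta,b}.
\]
Let $E$ and $u$ be the principal eigenvalue and the normalized eigenfunction of $A_{\kappa\delta+\rho b}(q^P)$. By uniqueness $u=u^P$. As in (a), $E\to E_0$ and $u\to\psi$ weakly in $W_2^2$. The equation
\begin{equation}\label{equ}
2\rho\,\partial u=-(A-E+\partial W)u
\end{equation}
shows that $2\rho\,\partial u\to-\psi\,\partial W$ weakly in $L_2$.

Put $u_1=u-u^\delta$. For $\gamma\in(\Gamma\cap P)\setminus\delta\R$ and large $\rho$ we have
\[
\bigl||\gamma|^2+2i(\kappa\delta+\rho b,\gamma)\bigr|\geq c\rho ,
\]
as is seen by treating the cases $|\gamma|^2\geq\rho$ and $|\gamma|^2<\rho$ separately. Since $u$ depends on two variables, it is bounded in $L_\infty$ by (\ref{apr}). So $q^Pu$ is bounded in $W_2^1$, and by (\ref{Four}) so is $\rho u_1$. Consequently $2\rho u_1\to-W\psi$ weakly in $W_2^1$.

Multiply (\ref{equ}) by $\psi^*$, which is the eigenfunction of the adjoint of $A$ and satisfies $\partial\psi^*=0$. Integrating by parts and using (\ref{equ}) again, we get
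\[
(E-E_0)\int u\psi^*=-\int W\psi^*\partial u=\frac1{2\rho}\int W\psi^*(A-E+\partial W)u .
\]
Since $W^\delta=0$, we may replace $(A-E)u$ by $(A-E)u_1$ in the last integral. Therefore
\[
4\rho^2(E-E_0)\int u\psi^*=\int W\psi^*(A-E)(2\rho u_1)-\frac12\int W^2\psi^*\,2\rho\,\partial u .
\]
The last term tends to $\frac16\int\psi\psi^*\partial(W^3)=0$. The first term on the right, understood as a bilinear form on $W_2^1$, tends to $-\int W\psi^*(A-E_0)(W\psi)$. For smooth $W$,
\[
W(A-E_0)(W\psi)=\tfrac12(A-E_0)(W^2\psi)+|\nabla W|^2\psi .
\]
So this limit is $-\int|\nabla W|^2\psi\psi^*$, and by density the same holds for $W\in W_2^1$. This proves (\ref{lim2}).

\subsection*{The proof of Lemma 2}

We may assume $q_0=\tilde q_0=0$. By Smith's theorem $\tilde q$ is smooth. The terms of (\ref{trace}) with $\omega\neq0$ are exponentially small as $\tau\to0$. So $Z(\tau,0;q)$ and $Z(\tau,0;\tilde q)$ have the same Taylor coefficients $a_j$, and $|a_j|\leq C^{j+1}j!$ by Appendix A. As in that appendix, put $H=\frac12\sum_k|\gamma_k|$ and
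\[
S(n,l)=\sum_{\gamma_1+\dots+\gamma_n=0}|\tilde q_{\gamma_1}\cdots\tilde q_{\gamma_n}|\,H^{2l}.
\]
In particular $S(2,m)=\sum|\tilde q_\gamma|^2|\gamma|^{2m}$. Isolating the term $n=2$ in formula (\ref{aj}) for $a_{m+2}$, and using (\ref{V}) and (\ref{V2}), we obtain
\[
\frac{S(2,m)}{2(2m+1)4^m\,m!}\leq|a_{m+2}|+\sum_{l=0}^{m-1}\frac{4^{-l}S(m+2-l,l)}{(m+2-l)!\;l!}.
\]
Fix an integer $r>d/2$. For $l<r$ we have $S(n,l)\leq C^n$, because $\tilde q$ is smooth. Hence, for $m\geq r$,
\begin{equation}\label{rec}
S(2,m)\leq C^{m+1}(m!)^2+6m\sum_{l=r}^{m-1}\frac{4^{m-l}\,m!}{(m+2-l)!\;l!}\,S(m+2-l,l).
\end{equation}

We sum these inequalities with polynomial weights. For an integer $K\geq1$ and $0\leq\sigma\leq1$ put $\phi(x)=(1+\sigma x/K)^K$, and define $c_m\geq0$ by
\[
\sum_{m\geq r}c_mx^{2m}=\tfrac12x^{2r}\bigl(\phi(x)^2+\phi(-x)^2\bigr).
\]
For $x\geq0$ this sum lies between $\frac12x^{2r}\phi(x)^2$ and $x^{2r}\phi(x)^2$. All constants below are independent of $K$ and $\sigma$. Since $c_{r+i}=\binom{2K}{2i}(\sigma/K)^{2i}$, we have $c_r=1$ and $c_{m+1}\leq C\sigma^2(m+1)^{-2}c_m$. Thus
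\[
c_m(m!)^2\leq C(C\sigma^2)^{m-r},\qquad c_m\,m\,\frac{m!}{l!}\leq c_l(C\sigma^2)^{m-l}\quad(r\leq l<m).
\]
Put $y(\sigma)^2=\sum|\tilde q_\gamma|^2|\gamma|^{2r}\phi(|\gamma|)^2$, which is finite and continuous in $\sigma$. Multiply (\ref{rec}) by $c_m$ and sum over $m$. For $\sigma\leq\sigma_0$, with $\sigma_0>0$ independent of $K$, we get
\begin{equation}\label{sum}
\tfrac12y^2\leq C+\sum_{n\geq3}\frac{(C\sigma^2)^{n-2}}{n!}\sum_{\gamma_1+\dots+\gamma_n=0}|\tilde q_{\gamma_1}\cdots\tilde q_{\gamma_n}|\,H^{2r}\phi(H)^2 .
\end{equation}
In the inner sum every $|\gamma_k|\leq H$. The function $\log\phi$ is concave and vanishes at $0$, so $\phi(|\gamma_k|)\geq\phi(H)^{|\gamma_k|/H}$. Therefore $\phi(H)^2\leq\prod_k\phi(|\gamma_k|)$. Also, the two largest $|\gamma_k|$ are at least $H/n$, so
\[
H^{2r}\leq n^{2r}\sum_{i<k}|\gamma_i|^r|\gamma_k|^r .
\]
Since $r>d/2$, we have $\sum|\tilde q_\gamma|\phi(|\gamma|)\leq Cy$. By Young's inequality the inner sum in (\ref{sum}) is at most $(Cy)^n$. Hence
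\[
y^2\leq C_1\bigl(1+\sigma^2y^3e^{C_1y}\bigr),\qquad0\leq\sigma\leq\sigma_0 .
\]
In particular $y(0)^2\leq C_1$. There is $\sigma_1>0$, independent of $K$, such that this inequality excludes $y^2=2C_1$ for $\sigma\leq\sigma_1$. By continuity $y(\sigma_1)^2<2C_1$. Letting $K\to\infty$ gives $\sum|\tilde q_\gamma|^2|\gamma|^{2r}e^{2\sigma_1|\gamma|}<\infty$, so $\tilde q$ is analytic.

\subsection*{The proof of Lemma 3}

Let $Y_\ell(\tau)$ be the difference of the two sums, and suppose that $\ell$ is the smallest length with $Y_\ell\not\equiv0$. Then (\ref{trace}) with $t=0$ gives $Y_\ell(\tau)=O(e^{-c/\tau})$ as $\tau\downarrow0$. So all Taylor coefficients of $Y_\ell$ vanish. By Appendix A, $Y_\ell$ is holomorphic for $\Rea\tau>0$, and
\[
|Y_\ell(\tau)|\leq C^{j+1}j!\,|\tau|^j\qquad(\Rea\tau>0,\ |\tau|\leq1,\ j\geq0).
\]
Minimizing over $j$ gives $|Y_\ell(1/s)|\leq Ce^{-c|s|}$ for $\Rea s\geq1$. A holomorphic function with this decay in a half-plane vanishes identically, by the Phragm\'en--Lindel\"of principle. This is a contradiction.

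\subsection*{The proof of Lemma 4}

(a) The matrix $M(q)^{-1}$ is a real analytic function of the coefficients of $q$. A fixed nontrivial rational relation in (A) has the form $\operatorname{tr}(BM(q)^{-1})=0$ with a symmetric matrix $B\neq0$. It is enough to show that this does not hold identically. For $q=2\eps\cos(\gamma,x)$, second order perturbation theory gives
\[
\Lambda_1(t)=|t|^2-\sum_\pm\frac{\eps^2}{|\gamma|^2\pm2(\gamma,t)}+O(\eps^3),\qquad
M^{-1}=\tfrac12\,\mathrm{Id}+\frac{4\eps^2}{|\gamma|^6}\,\gamma\otimes\gamma+O(\eps^3).
\]
An identical relation would force $(B\gamma,\gamma)=0$ for $\gamma=e_i$ and $\gamma=e_i+e_k$, that is, $B=0$.

(b) Use coordinates with respect to $e_1,\dots,e_d$, and write $\mathcal N_q(\gamma)=\sum\mathcal N_{ik}\gamma_i\gamma_k$. The values of $\tilde{\mathcal N}$ on $\Gamma$ are rational combinations of the $\mathcal N_{ik}$, and hence so are its coefficients. Thus $\tilde{\mathcal N}(\gamma)=\sum\mathcal N_{ik}\Phi_{ik}(\gamma)$, where $(\Phi_{ik})$ is a symmetric matrix of rational quadratic forms. By (A), $\Phi_{ik}(\gamma)=\gamma_i'\gamma_k'$ for all $\gamma\in\Gamma$. So the polynomial matrix $\Phi$ has rank one, and unique factorization gives $\Phi_{ik}=hv_iv_k$ with homogeneous real polynomials $h,v_i$. If the $v_i$ were constant, all $\gamma'$ would be parallel, which is impossible. Hence the $v_i$ are linear forms and $h$ is a positive constant. So there is a linear map $g$ with $g\gamma=\pm\gamma'$ for every $\gamma\in\Gamma$. It is orthogonal and maps $\Gamma$ into $\Gamma$. Therefore $g\in G$ and $\tilde{\mathcal N}=\mathcal N_q\circ g$.

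\subsection*{The proof of Lemma 5}

We use the following one-dimensional facts. Let $Q$ be smooth and $\tilde Q$ bounded, and let them have the same discriminant for (\ref{hill}). Then $\tilde Q$ is smooth, by Smith's theorem. The two functions have the same Korteweg--de Vries integrals, among which are
\begin{equation}\label{kdv}
\int Q,\qquad\int Q^2,\qquad\int\bigl(|\delta|^2Q'^2+2Q^3\bigr).
\end{equation}
These integrals bound all the Sobolev norms: if $\delta$ is fixed and $Q$ ranges over a bounded subset of $C^\infty$, then so does $\tilde Q$ (see \cite{Lax,MT}).

Take a trigonometric polynomial $p$ in the given open set. Adding a constant changes nothing, so assume $p_0=0$. Increasing $m$ only strengthens the assertion. So assume that $\Gamma(m)$ contains the frequencies of $p$ and all $e_i$, $e_i+e_k$.

\medskip
\emph{Step 1. The frequencies.} Call a \emph{pattern} either a pair $(\eta_1,\eta_2)$ or a noncollinear triple $(\eta_1,\eta_2,\eta_3)$ of points of $\Gamma$ whose differences lie in $\Gamma(m)$. Up to translation there are finitely many patterns.

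Each pattern has a translate consisting of maximal elements. To see this, we choose a translation $(v_1,v_2,0,\dots,0)$ after which the first two coordinates of each point are coprime. There are at most three points. So we can choose $(v_1,v_2)$ modulo $6$ such that no pair $(\eta_{j,1}+v_1,\eta_{j,2}+v_2)$ vanishes modulo $2$ or modulo $3$. Fix $v_1$ in its class with all $\eta_{j,1}+v_1\neq0$. For each of the finitely many primes $\geq5$ dividing these numbers, choose the residue of $v_2$ so that this prime divides no $\eta_{j,2}+v_2$. The Chinese remainder theorem gives $v_2$.

Make a finite list, indexed by $\nu$, in which one such translate $(\eta_{\nu j})$ of each pattern occurs twice. Choose $u_\nu\in\Gamma$ which are pairwise nonparallel, not parallel to any $\eta_{\nu j}$, and neither parallel nor orthogonal to any element of $\Gamma(m)$. If $d\geq3$, require also that
\begin{equation}\label{gen}
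\{u_\nu,\alpha,\alpha'\}\quad\text{and}\quad\{u_\nu,u_{\nu'},\alpha\}\quad\text{are linearly independent}
\end{equation}
for all nonparallel $\alpha,\alpha'\in\Gamma(m)$ and all $\nu\neq\nu'$. The $u_\nu$ can be chosen one after another, since $\Gamma$ is not covered by finitely many proper subspaces. Put
\[
\gamma_{\nu j}=Nu_\nu+\eta_{\nu j},
\]
where $N$ is large and is divisible by a nonzero $2\times2$ minor of each pair $(u_\nu,\eta_{\nu j})$. A prime dividing $\gamma_{\nu j}$ divides that minor, hence $N$, hence $\eta_{\nu j}$, which is impossible. So the $\gamma_{\nu j}$ are maximal. For large $N$ they lie on distinct lines, none of which meets $\Gamma(m)$.

\medskip
\emph{Step 2. The amplitudes.} For $\alpha\in\Gamma(m)$ put $\theta_\nu(\alpha)=(\alpha,u_\nu)$ if $d\geq3$. If $d=2$, put $\theta_\nu(\alpha)=(\alpha,u_\nu)/(\alpha,b_\nu)^2$, where $b_\nu$ is a unit normal to $u_\nu$. In both cases $\theta_\nu$ is real, odd and nowhere zero. We omit the index $\nu$ when it is fixed. The $2\times2$ or $3\times3$ matrix $T_\nu(p)$ with zero diagonal and
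\[
T_\nu(p)_{ji}=(j-i)\,\theta_\nu(\eta_j-\eta_i)\,p_{\eta_j-\eta_i}\qquad(i\neq j)
\]
is Hermitian. Let $f_\nu=(f_{\nu j})$ be a unit eigenvector of $T_\nu(p)$. For one copy of each pattern take it to belong to the largest eigenvalue, and for the other copy to the smallest. Put
\[
q=p^\eps+\eps\sum_{\nu,j}2\Rea\bigl(f^\eps_{\nu j}e^{i(\gamma_{\nu j},x)}\bigr).
\]
Here $p^\eps$ has frequencies in $\Gamma(m)$, and $p^\eps,f^\eps$ are chosen within $\eps$ of $p,f$ so that $q$ satisfies (A). This is possible by Lemma 4(a).

If $d\geq3$, we fix a large $N$ and let $\eps\to0$. Then $q\to p$ in a finite-dimensional subspace of $\mathcal X$. If $d=2$, we take $\eps=N^{-K}$ with a fixed $K\geq7$ and let $N\to\infty$. Then $q\to p$ in $C^{K-1}$, and we choose $K$ so large that $q$ eventually lies in the given open set.

For each $q$ of this sequence take any bounded $\tilde q$ with $E(\cdot\,;\tilde q)=E(\cdot\,;q)$. It suffices to prove that $\dist_m(q,\tilde q)\to0$ along a subsequence of any given subsequence.

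\medskip
\emph{Step 3. The form of $\tilde q$.} By the first part of Theorem 1, $\tilde q_0=0$, and $\tilde q^\delta$ and $q^\delta$ have the same discriminant for each $\delta$. By (\ref{kdv}), $\tilde q^\delta=0$ whenever $q^\delta=0$. So $\tilde q$ is a finite sum of smooth directional potentials. By the second part of Theorem 1, $\tilde q$ and $q$ have the same invariants $I(\delta,b)$.

Let $\tilde p^\eps$ be the part of $\tilde q$ on the lines that meet $\Gamma(m)$. It is bounded in $C^\infty$, and $\|\tilde p^\eps\|=\|p^\eps\|$. For $\delta=\gamma_{\nu j}$ write $\tilde q^\delta=\eps R(\zeta)$ with $R=\sum R_ne^{in\zeta}$. By (\ref{kdv}),
\[
\sum|R_n|^2=2|f^\eps_{\nu j}|^2,\qquad
\sum(n^2-1)|R_n|^2=-2\eps|\delta|^{-2}\int_FR^3 .
\]
The last integral is at most $C(\sum n^2|R_n|^2)^{1/2}$ in absolute value. So $\sum n^2|R_n|^2$ is bounded, and $\sum_{|n|\geq2}n^2|R_n|^2=O(\eps)$. Consequently
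\begin{equation}\label{form}
\tilde q=\tilde p^\eps+\eps r_1+\eps^{3/2}r_2,\qquad
r_1=\sum_{\nu,j}2\Rea\bigl(\tilde f^\eps_{\nu j}e^{i(\gamma_{\nu j},x)}\bigr),
\end{equation}
where $|\tilde f^\eps_{\nu j}|\to|f_{\nu j}|$. The frequencies of $r_2$ lie on the lines $\gamma_{\nu j}\R$. For $k=1,2$ we have $\|\nabla r_k\|=O(N)$ and $\sum_\gamma|(r_k)_\gamma|=O(1)$.

Pass to a subsequence along which $\tilde p^\eps\to\tilde p$ in $C^\infty$ and $\tilde f_\nu^\eps\to\tilde f_\nu$. Then $\|\tilde p\|=\|p\|$, and each $\tilde f_\nu$ is a unit vector.

\medskip
\emph{Step 4. The cubic invariants.} We claim that
\begin{equation}\label{key}
\bigl(T_\nu(\tilde p)\tilde f_\nu,\tilde f_\nu\bigr)=\bigl(T_\nu(p)f_\nu,f_\nu\bigr)\quad\text{for all }\nu .
\end{equation}
Fix $\nu$ and put $s_{ji}=\theta_\nu(\eta_j-\eta_i)\Rea(p_{\eta_j-\eta_i}f_i\bar f_j)$ for $i\neq j$. Define $\tilde s_{ji}$ in the same way from $\tilde p,\tilde f$. Since $s_{ij}=-s_{ji}$, the right side of (\ref{key}) equals $2\sum_jj\sum_{i\neq j}s_{ji}$. So it is enough to prove
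\begin{equation}\label{rows}
\sum_{i\neq j}\tilde s_{ji}=\sum_{i\neq j}s_{ji}\quad\text{for each }j .
\end{equation}
We use the invariant $I$ with $\delta=\gamma_j=\gamma_{\nu j}$. For $\tilde q$ it equals
\begin{equation}\label{cubic}
I(\delta,b)=-\sum\frac{(\gamma,\gamma')}{(b,\gamma)^2}\,\tilde q_\gamma\tilde q_{\gamma'}\tilde q_{\gamma''},
\end{equation}
where the sum is over $\gamma,\gamma'\in(\Gamma\cap P)\setminus\delta\R$ and $\gamma''\in\delta\Z\setminus\{0\}$ with $\gamma+\gamma'+\gamma''=0$. The weight is symmetric in $\gamma$ and $\gamma'$. We substitute (\ref{form}) into (\ref{cubic}). The same calculation applies to $q$, which is also of the form (\ref{form}).

\emph{Case $d\geq3$.} Let $P$ be spanned by $\gamma_i$ and $\gamma_j$, and put $\alpha=\eta_j-\eta_i$. By (\ref{gen}), for large $N$ the only lines in $P$ that can carry frequencies of $\tilde q$ are $\alpha\R$, $\gamma_i\R$ and $\gamma_j\R$. Two frequencies on $\alpha\R$ cannot add up to $-\gamma''$. Hence
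\[
I(\gamma_j,b)=-4\eps^2\,\frac{(\alpha,\gamma_i)}{(b,\alpha)^2}\,
\Rea\bigl(\tilde p^\eps_\alpha\,\tilde f^\eps_i\,\overline{\tilde f^\eps_j}\bigr)+O(\eps^{5/2}).
\]
The coefficient is nonzero and independent of $\eps$. Comparing $\tilde q$ with $q$, we get $\tilde s_{ji}=s_{ji}$, which gives (\ref{rows}).

\emph{Case $d=2$.} Now $P=\R^2$. The number $|\delta|\,|(b,\gamma)|$ is the area of a lattice parallelogram, so the weight in (\ref{cubic}) is at most $CN^2|\gamma||\gamma'|$. The third factor comes from $\eps r_1+\eps^{3/2}r_2$.

If the first two factors both come from $\tilde p^\eps$, then one of $\gamma,\gamma'$ has length at least $|\delta|/2$. Since $\tilde p^\eps$ is bounded in $C^\infty$, the sum of these terms is $O(N^{-k})$ for every $k$.

Among the other terms, those which contain $r_2$, or do not contain $\tilde p^\eps$, have the sum $O(\eps^{5/2}N^4)=o(\eps^2N)$, by the Cauchy--Schwarz inequality.

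There remain finitely many terms. Up to exchanging $\gamma$ and $\gamma'$, they have $\gamma''=\pm\gamma_j$ and $\gamma'=\pm\gamma_{\nu'i}$, and the factor with frequency $\gamma$ comes from $\tilde p^\eps$. Unless $\nu'=\nu$ and the two signs are opposite, $|\gamma|\geq cN$, and the term is again $O(N^{-k})$ for every $k$. Otherwise $\gamma=\pm(\eta_j-\eta_i)$. Since $\gamma_i/N\to u_\nu$ and $b\to\pm b_\nu$, we obtain
\[
\frac{I(\gamma_j,b)}{\eps^2N}\longrightarrow-4\sum_{i\neq j}\tilde s_{ji}.
\]
Comparing $\tilde q$ with $q$ gives (\ref{rows}) in this case too.

\medskip
\emph{Step 5. Conclusion.} By (\ref{key}) and the choice of the $f_\nu$, for every pattern
\begin{equation}\label{ineq}
\lambda_{\max}(T(\tilde p))\geq\lambda_{\max}(T(p)),\qquad
\lambda_{\min}(T(\tilde p))\leq\lambda_{\min}(T(p)),
\end{equation}
provided that the two copies of the pattern have the same matrix $T$. In general the copies have different weights $\theta_\nu$, and each inequality holds for the matrix of its own copy. We argue so that this makes no difference.

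For a pair with difference $\alpha$, the eigenvalues of $T_\nu(p)$ are $\pm|\theta_\nu(\alpha)p_\alpha|$. So the first inequality gives $|\tilde p_\alpha|\geq|p_\alpha|$ for all $\alpha\in\Gamma(m)$. Since $\|\tilde p\|=\|p\|$ and $p$ has no other frequencies,
\begin{equation}\label{mod}
|\tilde p_\alpha|=|p_\alpha|,\qquad\alpha\in\Gamma(m).
\end{equation}

For a triple put $\beta(p)=\Rea(p_{\eta_1-\eta_2}p_{\eta_2-\eta_3}p_{\eta_3-\eta_1})$. Then $\det T_\nu(p)=4\Theta_\nu\beta(p)$, where
\[
\Theta_\nu=\theta_\nu(\eta_1-\eta_2)\,\theta_\nu(\eta_2-\eta_3)\,\theta_\nu(\eta_3-\eta_1)\neq0 .
\]
Let $\chi$ and $\tilde\chi$ be the monic characteristic polynomials of $T_\nu(p)$ and $T_\nu(\tilde p)$. By (\ref{mod}), $\chi-\tilde\chi$ is the constant $4\Theta_\nu(\beta(\tilde p)-\beta(p))$. If the first inequality in (\ref{ineq}) holds, then $\chi\geq0$ at the largest root of $\tilde\chi$, so this constant is nonnegative. If the second holds, then $\chi\leq0$ at the smallest root of $\tilde\chi$, so it is nonpositive.

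It remains to arrange that $\Theta_\nu$ has the same sign for the two copies of a triple. The sign of $\theta_\nu(\alpha)$ is that of $(\alpha,u_\nu)$. Replacing $u_\nu$ by $-u_\nu$ preserves all the requirements of Step 1 and reverses the sign of $\Theta_\nu$. So the signs of the $u_\nu$ can be fixed in Step 1, before the amplitudes are chosen, so that all $\Theta_\nu>0$. With this choice the two copies give $\beta(\tilde p)\geq\beta(p)$ and $\beta(\tilde p)\leq\beta(p)$.

Thus $\dist_m(p,\tilde p)=0$. For $\alpha\in\Gamma(m)$ we have $q_\alpha\to p_\alpha$ and $\tilde q_\alpha\to\tilde p_\alpha$. Hence $\dist_m(q,\tilde q)\to0$, as required.

\subsection*{The proof of Lemma 6}

Put $\tilde z_\gamma=\tilde q_\gamma/|q_\gamma|$, so that $|\tilde z_\gamma|=1$. For noncollinear $x_1,x_2,x_3\in\Gamma$ put
\[
[x_1x_2x_3]=z_{x_1-x_2}\,z_{x_2-x_3}\,z_{x_3-x_1}.
\]
The corresponding product of the $\tilde z_\gamma$ has modulus $1$ and the same real part. So it equals $[x_1x_2x_3]^s$ with $s=\pm1$. By (B) the sign $s$ is unique, and it does not depend on the order of the vertices.

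Suppose that no three of $x_1,\dots,x_4$ are collinear and that their six differences are distinct up to sign. The identity
\[
[x_1x_2x_3]=[x_1x_2x_4]\,[x_2x_3x_4]\,[x_3x_1x_4]
\]
holds for both $z$ and $\tilde z$. By (B) we may compare the exponents of $z_{x_1-x_2}$, $z_{x_2-x_3}$ and $z_{x_3-x_1}$ in the identity for $\tilde z$. This shows that the four triangles have the same sign. For given $x_1,x_2,x_3$, every $x_4$ outside a finite union of lines is admissible. So any two triangles can be turned into one and the same triangle by replacing their vertices one at a time, without changing their signs. Hence $s$ is constant. Replacing $\tilde q(x)$ by $\tilde q(-x)$ if necessary, we may assume $s=1$.

Put $\chi(\gamma)=\tilde z_\gamma/z_\gamma$ and $\chi(0)=1$. Then $\chi(-\gamma)=\chi(\gamma)^{-1}$, and $\chi(\alpha+\alpha')=\chi(\alpha)\chi(\alpha')$ for nonparallel $\alpha,\alpha'$. If $\alpha,\alpha'$ are nonzero and parallel, and $\alpha+\alpha'\neq0$, take $\eta$ off their line. Then
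\[
\chi(\alpha+\alpha')\chi(\eta)=\chi(\alpha+\alpha'+\eta)=\chi(\alpha)\chi(\alpha'+\eta)=\chi(\alpha)\chi(\alpha')\chi(\eta).
\]
So $\chi$ is a character of $\Gamma$, that is, $\chi(\gamma)=e^{i(\gamma,a)}$ for some $a$. This means that $\tilde q(x)=q(x+a)$.

\section{Appendices}

\subsection*{Appendix A. The expansion of $Z(\tau,\omega;q)$}

Let $q$ be smooth. Expand the exponential in (\ref{Z}), insert the Fourier series of $q$, and take the Gaussian expectation. This gives
\begin{equation}\label{ser}
Z=\sum_{n\geq0}\frac{(-\tau)^n}{n!}\sum_{\gamma_1+\dots+\gamma_n=0}q_{\gamma_1}\cdots q_{\gamma_n}\int_{[0,1]^n}e^{i\sum s_k(\gamma_k,\omega)-\tau V}\,ds_1\cdots ds_n ,
\end{equation}
where $V=\mathbb E\bigl(\sum_k(\gamma_k,B_{s_k})\bigr)^2$. Equivalently,
\[
V=\min_{y_0\in\R^d}\int_0^1|y(s)-y_0|^2ds,\qquad y(s)=\sum_{k:\,s_k>s}\gamma_k .
\]
The values of $y$ are vertices of a closed polygon of length $2H$, where $H=\frac12\sum|\gamma_k|$. Take two points that divide the polygon into arcs of equal length. Every point of the polygon lies within $H/2$ of their midpoint. Hence
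\begin{equation}\label{V}
0\leq V\leq H^2/4 .
\end{equation}
For $n=2$ we have $V=H^2|s_1-s_2|(1-|s_1-s_2|)$, and so
\begin{equation}\label{V2}
\int_{[0,1]^2}V^m\,ds=\frac{(m!)^2}{(2m+1)!}H^{2m}\geq\frac{H^{2m}}{(2m+1)4^m}.
\end{equation}

Since $V\geq0$, the series (\ref{ser}) is holomorphic for $\Rea\tau>0$. Let $S(n,l)$ be defined for $q$ as in the proof of Lemma 2. For $\Rea\tau>0$, the remainder of the Taylor series of $e^{-\tau V}$ after $l$ terms is at most $|\tau V|^l/l!$ in absolute value. It follows that there are coefficients $a_j(\omega)$ such that, for $\Rea\tau>0$ and $|\tau|\leq1$,
\[
\Bigl|Z-\sum_{i<j}a_i(\omega)\tau^i\Bigr|\leq C_j|\tau|^j,\qquad|a_j(\omega)|\leq C_j,
\]
where
\[
C_j=\sum_{n\leq j}\frac{S(n,j-n)}{n!\,(j-n)!}+\sum_{n>j}\frac{S(n,0)}{n!}<\infty .
\]
If $q_0=0$ and $j\geq2$, then
\begin{equation}\label{aj}
a_j=a_j(0)=(-1)^j\sum_{n=2}^j\frac1{n!\,(j-n)!}\sum_{\gamma_1+\dots+\gamma_n=0}q_{\gamma_1}\cdots q_{\gamma_n}\int_{[0,1]^n}V^{j-n}\,ds .
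\end{equation}
If $q$ is analytic, then $\sum|q_\gamma|e^{\sigma|\gamma|}<\infty$ for some $\sigma>0$. Since $H^{2l}\leq(2l)!\,\sigma^{-2l}e^{\sigma H}$, we have $S(n,l)\leq(2l)!\,C^{n+l}$. Therefore $C_j\leq C^{j+1}j!$.

\subsection*{Appendix B. The proofs of (\ref{D1}) and (\ref{Ilim})}

Let $h(\zeta)=(|q_{\delta,b}|^2)^\delta$, which is an integrable function. Let $D(\mu,s)$ be the discriminant of (\ref{hill}) with the potential $Q+sh$. It is entire in $(\mu,s)$. Put $D_1(\mu)=\partial_sD(\mu,0)$.

The numbers $\mu(\kappa)$, $\kappa>0$, and $\mu_n(v)$, $2v\notin\Z$, are simple roots of $D=2\cosh2\pi\kappa$ and $D=2\cos2\pi v$ respectively. So their derivatives in $s$ at $s=0$ equal $-D_1/D'$. By first order perturbation theory these derivatives also equal
\[
\int_Fh\,w_\kappa\,dx=\mathcal J(\kappa)\qquad\text{and}\qquad\int_Fh\,|\varphi_{n,v}|^2dx=J(\delta,b,n,v).
\]
This proves (\ref{D1}).

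Regard $Q$ as a function of $z=\zeta/|\delta|$. It is continuous, because $q\in W_2^1$, and it has mean $0$. Write $\mu(\kappa)=-k^2$ with $k>0$. The functions $e^{\mp\kappa\zeta}\psi_{\pm\kappa}$ are the solutions of (\ref{hill}) that decay at $\pm\infty$. So $w_\kappa$ is proportional to the diagonal of the Green function of $-d^2/dz^2+Q+k^2$ on $\R$. By the Neumann series this diagonal equals
\[
\frac1{2k}-\frac1{4k^2}\int_\R e^{-2k|z-z'|}Q(z')\,dz'+O(k^{-5})=\frac1{2k}\Bigl(1-\frac{Q(z)}{2k^2}+o(k^{-2})\Bigr),
\]
uniformly in $z$. Since $w_\kappa$ has mean $1$, we get $w_\kappa=1+Q/(2\mu(\kappa))+o(1/\mu(\kappa))$ uniformly. Multiplying by $h$ and integrating gives (\ref{Ilim}).

\end{document}
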